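\documentclass[11pt]{amsart}
\usepackage{geometry, amssymb, hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\sm}{\smallsetminus}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{nn}[theorem]{}

\title[Uniform perfectness in dimension four]{Uniform perfectness for diffeomorphism and homeomorphism groups of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Burago, Ivanov, Polterovich and Tsuboi showed that the identity component of the
diffeomorphism group of a closed manifold is uniformly perfect if the dimension is not
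two or four. By the work of Bowden, Hensel and Webb this fails for surfaces.
We prove that it holds in dimension four, and that it also holds for the homeomorphism
group of any topological four-manifold. Eight commutators suffice in both cases, and
on all smooth manifolds of dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}
\label{INTRO}

Let $M$ be a connected $n$-manifold without boundary, and let $\Diff^r_c(M)_0$ be the
group of $C^r$ diffeomorphisms of $M$ which are joined to the identity by a compactly
supported isotopy. Mather \cite{Ma2} and Thurston \cite{Th} proved that this group is
perfect if $r\neq n+1$. Their theorems give no bound on the number of commutators
needed to express an element. A group for which such a bound exists is called
uniformly perfect.

Burago, Ivanov and Polterovich \cite{BIP} raised the problem of deciding for which
closed manifolds the commutator length, and more generally every conjugation invariant
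norm, is bounded on this group. They proved boundedness for spheres and for
three-manifolds. Tsuboi treated manifolds of odd dimension and manifolds without
handles of the middle index \cite{Ts1}, \cite{Ts2}, and then all closed manifolds of
even dimension at least six \cite{Ts3}. In the last case his bound depends on the
manifold. Fukui, Rybicki and Yagasaki \cite{FRY} extended these methods to classes of
open manifolds. In the opposite direction, Bowden, Hensel and Webb \cite{BHW} found
unbounded quasimorphisms on the groups of closed orientable surfaces of positive genus.
These results leave out dimension four, where the Whitney trick used in \cite{Ts3} is
not available. As far as we know this case has remained open.

We settle it here both for diffeomorphisms and for homeomorphisms. The second
statement is not a formal consequence of the first, since in dimension four
a homeomorphism need not be a limit of diffeomorphisms and a manifold need not be
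smoothable. Writing $\Diff^0$ for $\Homeo$, we consider two settings:
\begin{itemize}
\item[(S)] $M$ is smooth, $n\geq 3$, $1\leq r\leq\infty$ and $r\neq n+1$;
\item[(T)] $M$ is a topological manifold, $n=4$ and $r=0$.
\end{itemize}
We do not assume that $M$ is compact or orientable. Let $G(M)$ be the group of
homotopy classes, relative to the ends, of compactly supported $C^r$ isotopies of $M$
starting at the identity. It maps onto $\Diff^r_c(M)_0$, and for closed $M$ it is the
universal cover of that group.

\begin{theorem}
\label{MAIN}
In either setting every element of $G(M)$, and hence of $\Diff^r_c(M)_0$, is a product
of eight commutators. It is also a product of $4n+15$ elements each of which is
supported in a ball.
\end{theorem}

Besides covering dimension four, the theorem removes the dependence on $M$ in the higher
even dimensions. We have not tried to optimize the constants, and smaller ones are known
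for the commutator length in odd dimensions. The linear growth of the second bound cannot
be improved: a translation of the $n$-torus needs at least $n+1$ balls, since fewer
balls do not cover the torus.

\begin{corollary}
\label{COR}
In either setting the following hold.
\begin{itemize}
\item[1)] If $f,g\in\Diff^r_c(M)_0$ and $g\neq 1$, then $f$ is a product of at most
$8(4n+15)$ conjugates of $g$ and $g^{-1}$. All conjugation invariant norms and all
quasimorphisms on $\Diff^r_c(M)_0$ are bounded.
\item[2)] If $M$ is closed, then every $M$-bundle with structure group $\Diff^r_c(M)_0$
over a closed oriented surface of genus at least eight admits a flat structure.
\end{itemize}
\end{corollary}

Theorem \ref{MAIN} is deduced by the algebraic methods of \cite{BIP} and \cite{Ts1}
from a geometric factorization.

\begin{definition}
\label{SKELETA}
Let $M$ be a smooth $n$-manifold and let $m=\lfloor n/2\rfloor$. A \emph{pair of
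skeleta} in $M$ consists of the $m$-skeleta $K$, $L$ of two smooth triangulations of
$M$, such that each open simplex of $K$ is transverse to each open simplex of $L$.
\end{definition}

\noindent Such pairs exist: take for $L$ the image of $K$ under a generic diffeomorphism.

\begin{theorem}
\label{MAIN2}
In either setting, assume that $M$ has a smooth structure and let $K,L$ be a pair of
skeleta. Every element of $G(M)$ is conjugate to a product $a\,c\,b_1\cdots b_7$, where
$a$ comes from $G(M\sm L)$, $c$ comes from $G(M\sm K)$, and each $b_i$ is supported in
a ball.
\end{theorem}

If $n$ is even, a generic smooth isotopy of $K$ creates and cancels pairs of
intersection points with $L$. We do not try to remove these intersections. We arrange
instead that all pairs are created at once and later cancelled at once. Each of these
two events takes place in a disjoint union of balls, and so in a single ball. The idea of
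performing finger moves before Whitney moves is due to Quinn \cite[\S4]{Q2}; see also
\cite{GGH}. Its counterpart for crossing changes is used in \cite{BIP} and \cite{Ts1}.
We prove the version that we need.

For homeomorphisms this seems to call for a parametrized form of topological
transversality. We avoid it by an argument with some resemblance to that of Badzioch and Dorabia{\l}a
\cite{BD}. To prove additivity of torsion for bundles split along a hypersurface, they
pass to homeomorphisms which are products on a bicollar and then to a discrete structure
group, where constructions made for a single manifold suffice. We likewise treat
$G(M)$ as a discrete group. It is generated by elements which fix a neighborhood of a given
surface and elements which move that surface inside a hypersurface. Before applying
a generator of the second kind we make the other surface a product on a bicollar of the
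hypersurface. This uses transversality only without parameters. The reduction of an
isotopy to elementary moves is also in the spirit of Hudson and Zeeman \cite{HZ}.

\begin{nn}{\bf Organization of the paper.}
Section \ref{ISOTOPIES} collects the results that we quote. In Section \ref{FINGERS} we
show that finger moves can be reordered, and in \S\ref{SMOOTH} we decompose smooth
isotopies into such moves. Theorem \ref{MAIN2} is derived in \S\ref{FACTOR} from a density
statement, whose topological case is proved in \S\ref{TOP}. Section \ref{PERFECT}
contains the proofs of Theorem \ref{MAIN} and Corollary \ref{COR}.
\end{nn}

\section{Groups of isotopies}
\label{ISOTOPIES}

\begin{notation}
All isotopies start at the identity and have compact support. The group $G(W)$ is defined
for any manifold $W$, and it acts on $W$ through the time one maps. For an open set
$U\subseteq W$ we also write $G(U)$ for the image of $G(U)$ in $G(W)$, and we call its
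elements supported in $U$. Elements with disjoint supports commute, and
$gG(U)g^{-1}=G(gU)$. When $W$ is relatively compact in $M$, approximation in $G(W)$ means
uniform $C^r$ approximation of representing isotopies. It is compatible with products and inverses.

A ball is an embedded copy of $\RR^n$. By $B\subseteq G(W)$ we denote the set of elements
supported in a finite union of disjoint balls. It is closed under inversion and
conjugation, so $XB=BX$ for every subset $X$ of $G(W)$. If $W$ is connected, each element
of $B$ is supported in a single ball. Indeed, after a conjugation its support lies in a
prescribed neighborhood of a finite set, and a finite set is contained in a ball.
\end{notation}

\begin{nn}{\bf Fragmentation.}
\label{FRAG}
Let $U_1,\dots,U_k$ be open sets covering a compact set $E$. Every sufficiently small
isotopy supported in $E$ is a product of isotopies supported in $U_1,\dots,U_k$, in this
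order. See \cite[\S2.1]{Ba} for $r\geq 1$, and Theorem 5.1 and the proof of Corollary 1.3
in \cite{EK} for $r=0$. In particular the groups $G(U)$, for $U$ in any open cover of $W$,
generate $G(W)$.

We use the following form of isotopy extension. Let $f_t$ be an isotopy with support $E$,
let $F$ be a closed set, and let $O$ be an open set containing $f_t(F\cap E)$ for all $t$. Then
\begin{equation}
\label{EXT}
f\in G(O)\,G(W\sm F).
\end{equation}
To see this, subdivide the time interval and fragment each $f_tf_{t_i}^{-1}$ with respect to
$O$ and $W\sm f_{t_i}(F)$. The first factors concatenate to an isotopy supported in $O$ which
agrees with $f_t$ near $F$.
\end{nn}

\begin{nn}{\bf Perfectness.}
\label{MT}
The group $G(\RR^n)$ is perfect. In the setting (S) this is the theorem of Mather and
Thurston \cite{Ma2}, \cite{Th}; see also \cite[Ch.~2]{Ba}. For $r=0$ the Alexander trick
identifies $G(\RR^n)$ with $\Homeo_c(\RR^n)$, which is acyclic \cite{Ma1}.
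\end{nn}

\begin{nn}{\bf Topological four-manifolds.}
\label{QUINN}
The following results are needed only in the setting (T).
\begin{itemize}
\item[1)] A connected noncompact four-manifold has a smooth structure \cite{Q1},
\cite[\S8.2]{FQ}.
\item[2)] (Smoothing of handles of index $0$ and $1$; \cite[\S2.2]{Q1}, \cite[\S8.1]{FQ}.)
Let $g$ be a compactly supported homeomorphism of a smooth four-manifold, and let $T$ be a
properly and smoothly embedded graph. There is an arbitrarily small isotopy $u$ such that
$ug$ is a diffeomorphism near $T$.
\item[3)] (Transversality; \cite{Q3}, \cite[\S9.5]{FQ}, compare \cite[Essay III, \S1]{KS}.)
We need two cases. All submanifolds here are locally flat and closed as subsets. First, a
curve and a surface with compact intersection in a four-manifold can be made disjoint by a compactly
supported isotopy. Second, let $N$ be a hypersurface with a bicollar $N\times\RR$. Call a
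surface \emph{vertical} near $E\subseteq N$ if near $E$ it equals $\Gamma\times\RR$, for a
locally flat one-manifold $\Gamma$ in a neighborhood of $E$ in $N$. If a surface is vertical
near a closed set $E_0\subseteq N$, and $E\subseteq N$ is compact, then an arbitrarily small
isotopy supported away from $E_0$ makes it vertical near $E$.
\item[4)] (Taming; \cite{Bi}.) Let $\Gamma$ be a locally flat one-manifold, closed in a smooth
three-manifold, and smooth near a closed set $E_0$. An arbitrarily small isotopy supported away
from $E_0$ makes $\Gamma$ smooth near any given compact set.
\end{itemize}
\end{nn}

\section{Finger moves}
\label{FINGERS}

In Sections \ref{FINGERS}, \ref{SMOOTH} and \ref{TOP} we let $W$ be a relatively compact open
subset of a smooth $n$-manifold. We take $r=\infty$ in the setting (S), and $r=0$, $n=4$ in the
setting (T). Charts and isotopies are of class $C^r$ unless we call them smooth.

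\begin{nn}{\bf Pairs of stratified sets.}
\label{PAIRS}
A stratified set of dimension $q$ is a closed set $S\subseteq W$ with a closed subset $S'$,
such that $S\sm S'$ is a smooth $q$-dimensional submanifold and $S'$ is a countable union of
smooth submanifolds of smaller dimension. Let $H_S\subseteq G(W)$ be the subgroup represented
by isotopies which preserve $S$ at all times and are stationary near $S'$. It contains
$G(W\sm S)$.

We fix stratified sets $T$ and $S$ of dimensions $p$ and $q$, and we put $d=p+q+1-n$. We assume
that one of the following holds:
\begin{itemize}
\item $d=0$, $p,q\geq 1$, and $S\cap T=\emptyset$;
\item $d=1$, $p,q\geq 2$, $S'=T'=\emptyset$, and $T$ is transverse to $S$.
\end{itemize}
In both cases $d<p$, $d<q$ and $d+2<n$. We write $g\sim g'$ if $g'\in H_S\,g\,H_T$.
\end{nn}

Give $\RR^n=\RR^d\times\RR\times\RR^{p-d}\times\RR^{q-d}$ the coordinates $(s,z,u,v)$.
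For a smooth function $\theta(s,u)$ set
$$S_\ast=\{z=0,\ u=0\},\qquad T_\theta=\{z=\theta(s,u),\ v=0\}.$$
Thus $T_1$, given by the constant function $1$, is disjoint from $S_\ast$.

\begin{definition}
A \emph{finger} at $g\in G(W)$ consists of an open embedding
$e\colon\RR^n\to W\sm(S'\cup gT')$ with $e^{-1}(S)=S_\ast$ and $e^{-1}(gT)=T_1$, together with
a smooth isotopy of $\RR^n$ whose time one map takes $T_1$ to some $T_\theta$. Transporting
this isotopy by $e$ gives an element of $G(W)$. A \emph{system of fingers} is a finite,
possibly empty, set of fingers whose charts have disjoint images. Its \emph{product} is the
product $b\in B$ of the transported elements. We write $g\leq g'$ if $g'\sim bg$ for some
system of fingers at $g$.
\end{definition}

If $h\in H_S$ and $k\in H_T$, then composing the charts with $h$ turns a system at $g$ with
product $b$ into a system at $hgk$ with product $hbh^{-1}$. Hence $\leq$ depends only on the
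$\sim$-classes. In particular the group
$$J_g=H_S\cap gH_Tg^{-1}$$
acts on the systems at $g$ without changing the class of $bg$.

A chart of a finger can also be \emph{restricted} to a relatively compact box, without changing
the product. For this we precompose it with a product of radial embeddings of the four factors
of $\RR^n$ which have bounded images and are the identity on sufficiently large balls.

The main result of this section is the following

\begin{proposition}
\label{ORDER}
The relation $\leq$ is transitive. If $g\leq g_1$ and $g\leq g_2$, then there is $g_3$ with
$g_1\leq g_3$ and $g_2\leq g_3$.
\end{proposition}

Both assertions come from one general position argument.

\begin{lemma}
\label{AVOID}
Let $e_i\colon\RR^n\to W\sm(S'\cup gT')$ be finitely many open embeddings with disjoint images,
such that $e_i^{-1}(S)=S_\ast$ and $e_i^{-1}(gT)=T_{\theta_i}$. Let $E$ be a compact subset of
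the union of their images. After restriction, any system of fingers at $g$ can be moved by an
element of $J_g$ so that its charts miss $E$.
\end{lemma}

\begin{proof}
Replacing the coordinate $z$ by $z-\theta_i(s,u)+\theta_i(s,0)$ preserves $S_\ast$, so we may
assume that $\theta_i$ does not depend on $u$. The vector field $-u\partial_u-v\partial_v$ is
then tangent to both $S_\ast$ and $T_{\theta_i}$. Let $\Pi_i$ be the image under $e_i$ of the
$(d+1)$-plane $\{u=v=0\}$. Cutting off the vector field outside a large box, we find a compact
set $Z\subseteq\bigcup\Pi_i$ such that elements of $J_g$ carry $E$ into any neighborhood of $Z$.

In the chart of a finger use the field
$-s\partial_s-u\partial_u-v\partial_v+\zeta(z)\partial_z$, where $\zeta$ is positive for $z<0$,
zero on $[0,1]$ and negative for $z>1$. It is tangent to $S_\ast$ and $T_1$. So elements of
$J_g$ carry the restricted charts into any neighborhood of the union $\alpha$ of the arcs
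$\{s=u=v=0,\ 0\leq z\leq 1\}$. Each arc has one end in $S\sm gT$, the other end in $gT\sm S$,
and its interior in the complement of $S\cup gT$.

We claim that an element of $J_g$ moves $\alpha$ off $Z$. The compact sets $Z\cap S$ and
$Z\cap gT$ have dimension at most $d<\min(p,q)$. We can therefore move the ends of the arcs off
$Z$ by small translations along $S_\ast$ and $T_1$, cut off near these ends. After this,
$\alpha\cap Z$ is a compact subset of $W\sm(S\cup gT)$. Choose a neighborhood of $\alpha\cap Z$
which is disjoint from $S\cup gT$. Since $1+(d+1)<n$, an isotopy supported in this neighborhood
moves $\alpha$ off $Z$. In the setting (T) this is the first case of \ref{QUINN}(3), in its
relative form which gives transversality to the planes $\Pi_i$ near the closed set $Z$.

Replace the system by its image, so that $\alpha\cap Z=\emptyset$. Choose $j_1,j_2\in J_g$
which carry $E$ and the restricted charts into disjoint neighborhoods of $Z$ and $\alpha$,
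respectively. Then $j_1^{-1}j_2$ moves the restricted charts off $E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ORDER}]
Let $b$ be the product of a system at $g$, and let $E$ be the union of the closures of its
restricted charts.

Suppose that $b'$ is the product of a system at $bg$. In the original charts of the first system
the set $bgT$ has the form $T_\theta$. By Lemma \ref{AVOID}, applied at $bg$, we may assume that
the charts of the second system miss $E$. Outside $E$ the sets $gT$ and $bgT$ agree, and
$gT'=bgT'$. So the two systems together form a system at $g$, and $g\leq b'bg$. This proves
transitivity.

Suppose next that $b'$ is the product of another system at $g$. By Lemma \ref{AVOID}, applied
at $g$, we may again assume that its charts miss $E$. Then $b$ and $b'$ commute, the second
system is a system at $bg$, and the restricted first system is a system at $b'g$. We take
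$g_3=bb'g$.
\end{proof}

Let $\approx$ be the equivalence relation generated by $\leq$.

\begin{corollary}
\label{TWOBALLS}
If $1\leq g$ then $g\in H_SH_TB$. If $1\approx g$ then $g\in H_SH_TB^2$.
\end{corollary}

\begin{proof}
The first statement follows from the definition. By Proposition \ref{ORDER}, having a common
upper bound is an equivalence relation, so it coincides with $\approx$. Thus $1\approx g$ gives
$b'g\sim b$ for some $b,b'\in B$, and $g\in BH_SBH_T$.
\end{proof}

\section{Smooth isotopies}
\label{SMOOTH}

\begin{definition}
For $d=0$ we call $g\in G(W)$ \emph{regular} if $gT\cap S=\emptyset$, and \emph{accessible} if
in addition $1\leq g$. For $d=1$ we call $g$ \emph{regular} if near $S$ the set $gT$ is a smooth
submanifold transverse to $S$, and \emph{accessible} if in addition $1\approx g$.
\end{definition}

\begin{proposition}
\label{DENSE}
The accessible elements are dense in $G(W)$.
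\end{proposition}

In the setting (S) this is the case $g=1$ of the next lemma. The proof in the setting (T) is
postponed until \S\ref{TOP}. We say that $gT$ is smooth on an open set if the pair $(gT,gT')$
restricts to a stratified set there.

\begin{lemma}
\label{GENERIC}
Let $g$ be accessible and let $\varphi$ be a smooth isotopy. Assume that $gT$ is smooth on a
neighborhood of the closed set $\bigcup_t\varphi_t^{-1}(S)$. Then after an arbitrarily small
smooth perturbation of $\varphi$ the element $\varphi g$ is accessible.
\end{lemma}

\begin{proof}
Put $g_t=\varphi_tg$. The hypothesis persists under small perturbations of $\varphi$. By Thom's
transversality theorem we may assume that $g_tT$ misses $S'$ and $g_tT'$ misses $S$ for all $t$,
and that $(x,t)\mapsto\varphi_t(x)$, as a map on $gT\times[0,1]$, is transverse to $S$. The
preimage of $S$ is then a $d$-manifold. We may also assume that $t$ is a Morse function on it,
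whose finitely many critical points have distinct values in $(0,1)$. For $d=0$ every point counts
as critical. The element $g_t$ is regular unless $t$ is a critical value.

\vskip .2cm
\noindent{\it Intervals without critical values.}
We show that the $\sim$-class of $g_t$ is constant on such an interval $[t_0,t_1]$. Let $X_t$
generate $\varphi_t$. We construct a smooth compactly supported field $Y_t$ with three
properties: it is tangent to $S$ and zero near $S'$; it equals $X_t$ near $g_tT'$ and near the
points where $g_tT$ is not smooth; and $X_t-Y_t$ is tangent to $g_tT$ elsewhere. Off $S$ take
$Y_t=X_t$. Near a point of $S\sm g_tT$ take $Y_t=0$. Near a point of $S\cap g_tT$ choose
coordinates, smooth in $t$, in which $S$ and $g_tT$ are complementary coordinate planes, and take
the component of $X_t$ parallel to $S$. A partition of unity on $W\times[t_0,t_1]$ combines these
choices. If $h_t$ is the flow of $Y_t$ starting at $t_0$, then $h_t\in H_S$ and
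$g_{t_0}^{-1}h_t^{-1}g_t\in H_T$. Hence $g_t\sim g_{t_0}$.

\vskip .2cm
\noindent{\it The form of a critical point.}
Translate time so that the critical value is $0$. At the critical point the tangent spaces of $S$
and $g_0T$ meet in a space of dimension $d$. So there are local coordinates in which $S=S_\ast$ and
$$g_tT=\{z=\theta_t(s,u),\ v=\nu_t(s,u)\}.$$
Replace $v$ by $v-\nu_t(s,u)$ and $z$ by $z-\theta_t(s,u)+\theta_t(s,0)$. This preserves $S_\ast$,
and now $\nu_t=0$ and $\theta_t$ depends only on $s$. By transversality
$\partial_t\theta_t\neq 0$ at the origin, so the zero set of $\theta_t(s)$ is a graph $t=\tau(s)$.
By the Morse lemma we may assume that $\tau(s)=|s|^2$, after reversing time if necessary. Then
$\theta_t(s)$ is the product of $|s|^2-t$ and a nowhere zero function of $(s,t)$. Dividing $z$ by
that function we obtain
\begin{equation}
\label{MODEL}
S=S_\ast,\qquad g_tT=\{z=|s|^2-t,\ v=0\}.
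\end{equation}
These coordinates depend on $t$. Their variation is generated by a local vector field tangent to
$S$. We cut off this field and multiply $g_t$ by the resulting elements of $H_S$. We may thus
assume that (\ref{MODEL}) holds for $|t|\leq\varepsilon$ in a fixed box
$O=\{|s|,|z|,|u|,|v|<\eta\}$, where $\eta<1/4$, and that $O$ misses $S'$ and $g_tT'$.

\vskip .2cm
\noindent{\it Passing a critical point.}
Let $\chi(s,u)\in[0,1]$ be a smooth function with compact support in $\{|s|,|u|<\eta\}$ which
equals $1$ near the origin. Let $\beta_c$ be the flow of a field supported in $O$ which equals
$\chi\partial_z$ on $\{v=0,\ |z|\leq\eta/2\}$. Decrease $\varepsilon$ so that
$\eta^2+3\varepsilon<\eta/2$, and so that $|s|^2>\varepsilon$ whenever $\chi(s,0)<1$. In $O$ the
set $\beta_{t+\varepsilon}g_tT$ is the graph of
$$|s|^2-t+(t+\varepsilon)\chi(s,u).$$
This function is positive for $u=0$, so the graph misses $S$. The path
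$\beta_{t+\varepsilon}g_t$, $|t|\leq\varepsilon$, therefore has no critical values, and the first
step gives $g_{-\varepsilon}\sim g':=\beta_{2\varepsilon}g_\varepsilon$.

Identify $O$ with $\RR^n$ by radial diffeomorphisms of its four factors. Then $g'T=T_\theta$ with
$\theta(s,0)>0$. In the new coordinate $(z-\theta(s,u)+\theta(s,0))/\theta(s,0)$ we have
$S=S_\ast$ and $g'T=T_1$, while $g_\varepsilon T$ is still a graph. So $\beta_{-2\varepsilon}$
defines a finger at $g'$, and $g_{-\varepsilon}\leq g_\varepsilon$.

It follows that $g\approx\varphi g$. If $d=0$ there is no variable $s$, and no reversal of time is
needed to obtain (\ref{MODEL}). In that case Proposition \ref{ORDER} gives $g\leq\varphi g$.
\end{proof}

\section{The factorization theorem}
\label{FACTOR}

In this section we assume Proposition \ref{DENSE} in both settings and deduce Theorem \ref{MAIN2}.

\begin{lemma}
\label{DENSE2}
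If $d=0$ then $G(W\sm S)\,G(W\sm T)\,B$ is dense in $G(W)$. If $d=1$ then $H_SH_TB^2$ is dense in
$G(W)$.
\end{lemma}

\begin{proof}
In view of Proposition \ref{DENSE} and Corollary \ref{TWOBALLS} we only need to check that
$H_SH_T\subseteq G(W\sm S)\,G(W\sm T)$ if $d=0$. If $h_t$ preserves $S$ and $k_t$ preserves $T$,
then $h_tk_t(T)=h_t(T)$ misses $S$ for all $t$. Apply (\ref{EXT}) with $F=T$ and $O=W\sm S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN2}]
Put $A=G(M\sm L)$ and $C=G(M\sm K)$. Let $f\in G(M)$ be supported in a relatively compact open set
$W$. We first show that $f$ can be approximated by isotopies supported in $W$ whose classes lie in
$ACB^6$. For $r\geq 1$ smooth isotopies are dense among $C^r$ isotopies, so for this purpose we may
assume that $r$ is $0$ or $\infty$. Subsets of $M$ will be intersected with the relevant open set
without a change of notation.

If $n=2m+1$ then $K$ and $L$ are disjoint, and we apply Lemma \ref{DENSE2} with $S=L$ and $T=K$.

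Let $n=2m$, so that $m\geq 2$. Denote by $P$ and $Q$ the $(m-1)$-skeleta of $K$ and $L$. By
transversality $P\cap L=K\cap Q=\emptyset$. Put $W_1=W\sm P$ and $W_2=W_1\sm Q$. We use Lemma
\ref{DENSE2} three times.
\begin{itemize}
\item[1)] In $W$ take $S=L$ and $T=P$. Then $d=0$, so $G(W\sm L)\,G(W_1)\,B$ is dense in $G(W)$.
\item[2)] In $W_1$ take $S=K$ and $T=Q$. Again $d=0$. Passing to inverses we see that
$G(W_2)\,G(W\sm K)\,B$ is dense in $G(W_1)$.
\item[3)] In $W_2$ the sets $S=L$ and $T=K$ are transverse closed submanifolds and $d=1$. So
$H_LH_KB^2$ is dense in $G(W_2)$.
\end{itemize}
The support of an isotopy of $W_2$ which preserves $L$ meets $L$ in a compact invariant subset of
finitely many open simplices. This subset lies in a union of disjoint balls of $M$. By (\ref{EXT}) we
obtain $H_L\subseteq BA$ in $G(M)$, and in the same way $H_K\subseteq BC$. Therefore $f$ is approximated
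by elements of
$$A\cdot(BA\cdot BC\cdot B^2)\cdot CB\cdot B=ACB^6.$$

Thus in both cases $f=f'h$, where $f'\in ACB^6$ and $h$ is an arbitrarily small isotopy supported in
$W$. The finite set $K\cap L\cap\overline W$ lies in a ball $O$, and the open sets $M\sm K$, $O$,
$M\sm L$ cover $\overline W$. By \ref{FRAG} we may assume that $h\in CBA$. Then $f\in ACB^7A$, and so
$f$ is conjugate to an element of $ACB^7$.
\end{proof}

\section{From topological to smooth isotopies}
\label{TOP}

We now prove Proposition \ref{DENSE} in the setting (T). If $d=0$ we assume that $T$ is a smoothly
embedded graph, which is the only case used in \S\ref{FACTOR}. If $d=1$ then $S$ and $T$ are smooth
surfaces.

For $d=1$, a \emph{push} is a smooth isotopy which is supported in a smooth chart $\RR^4\subseteq W$
with $S\cap\RR^4=\RR^2\times 0$, and which preserves the hyperplane $N=\RR^3\times 0$ at all times.
For $d=0$ we call any smooth isotopy a push. The inverse of a push is a push.

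\begin{lemma}
\label{GENERATORS}
The group $G(W)$ is generated by $G(W\sm S)$ and the pushes.
\end{lemma}

\begin{proof}
By \ref{FRAG} it suffices to consider an element $b$ supported in a smooth chart. For $d=1$ we may
assume that this chart misses $S$, in which case there is nothing to prove, or that it meets $S$ in
$\RR^2\times 0$. A long translation in the third coordinate, cut off outside a large ball, is then a push
$\varphi$ which moves the support of $b$ off $S$. For $d=0$ we obtain such a push by contracting the
support towards a point which is not in $S$. In both cases $\varphi b\varphi^{-1}\in G(W\sm S)$.
\end{proof}

\begin{lemma}
\label{BICOLLAR}
Let $g$ be regular and let $\varphi$ be a push. There is an arbitrarily small isotopy $u$ supported in
$W\sm S$ such that $ugT$ is smooth on a neighborhood of $\bigcup_t\varphi_t^{-1}(S)$.
\end{lemma}

\begin{proof}
Let $d=0$. By \ref{QUINN}(2) a small isotopy makes $gT$ smooth everywhere. Since $gT$ misses $S$, we can
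use \ref{FRAG} to replace it by a small isotopy supported in $W\sm S$ which has the same effect near $gT$.

Let $d=1$, and work in the chart of the push. We have $\bigcup_t\varphi_t^{-1}(S)\subseteq S\cup E$ for a
compact set $E\subseteq N$. Near $S$ the surface $gT$ is smooth. At the isolated points of $gT\cap S$ it is
transverse to $S$, and hence to $N$. Choose a smooth vector field transverse to $N$ which is tangent to $gT$
near these points. It gives a smooth bicollar $N\times\RR$ in which $gT$ is vertical near $S\cap N$.

By \ref{QUINN}(3) a small isotopy supported away from $S$ makes $gT$ vertical near $E$. So in
$N_0\times(-\delta,\delta)$, for some neighborhood $N_0$ of $E$ in $N$, the surface now equals
$\Gamma\times(-\delta,\delta)$. Here $\Gamma$ is a locally flat one-manifold which is smooth near $S$. By
\ref{QUINN}(4) there is a small isotopy $k_t$ supported in $N_0\sm S$ such that $k_1(\Gamma)$ is smooth near
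$E$. Let $\lambda\colon(-\delta,\delta)\to[0,1]$ be a continuous function with compact support which equals $1$
near $0$. The isotopy
$$(x,w)\mapsto(k_{t\lambda(w)}(x),w)$$
is small and supported away from $S$. It carries the surface to one which equals $k_1(\Gamma)\times\RR$ near
$E$, and is therefore smooth there. Nothing has changed near $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{DENSE} in the setting {\rm(T)}]
Let $g$ be accessible. If $x\in G(W\sm S)$ then $xg$ is regular and $xg\sim g$, so $xg$ is accessible. If
$\varphi$ is a push, choose $u$ as in Lemma \ref{BICOLLAR}. Then $ug$ is accessible, and by Lemma
\ref{GENERIC} so is $\varphi'ug$ for some $\varphi'$ arbitrarily close to $\varphi$. Hence $\varphi g$ is a limit
of accessible elements.

The closure of the set of accessible elements thus contains $1$ and is invariant under left multiplication by
the generators of Lemma \ref{GENERATORS} and their inverses. It is therefore equal to $G(W)$.
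\end{proof}

\section{Uniform perfectness}
\label{PERFECT}

It remains to count commutators. We write $[x,y]=xyx^{-1}y^{-1}$ and denote by $D$ the set of commutators in
$G(M)$. This set is invariant under conjugation, and it contains $xy$ whenever $x$ is conjugate to $y^{-1}$.

Let $M$ be smooth and $m=\lfloor n/2\rfloor$. Call an open set $U\subseteq M$ \emph{thin} if for each compact
$E\subseteq U$ there is a compact set $Z\subseteq M$, which is a finite union of smooth submanifolds of dimension at most
$n-m-1$, such that elements of $G(M)$ carry $E$ into any neighborhood of $Z$.

Balls are thin. So is the complement of the $m$-skeleton of a smooth triangulation. Indeed, in the handle
decomposition given by the triangulation we can choose the handles of index at most $m$ so that they miss $E$. The
remaining handles, read in the opposite order, have index at most $n-m-1$. So $E$ lies in a finite handlebody with
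such handles, and a gradient flow contracts this handlebody into any neighborhood of the union of its core cells.

The next lemma is the displacement argument of \cite{BIP} and \cite{Ts1}.

\begin{lemma}
\label{THIN}
If $U$ is thin, then $G(U)\subseteq D^2$ and $G(U)\subseteq B^{2n+3}$.
\end{lemma}

\begin{proof}
Let $a\in G(U)$. By \ref{FRAG} and \ref{MT} we have $a=c_0\cdots c_{k-1}$, where $c_i$ is the commutator of two
elements supported in a ball $O_i$ which is relatively compact in $U$. Choose $Z$ for the compact set
$\bigcup\overline O_i$.

Since $2(n-m-1)<n$, there is an arbitrarily small smooth isotopy $F$ such that the sets $Z_i=F^i(Z)$,
$0\leq i<k$, are disjoint. We obtain it inductively: if $Z_0,\dots,Z_j$ are disjoint, we perturb $F$ near $Z_j$ so
that $F(Z_j)$ misses all of them. A compact neighborhood of $Z$ is covered by $n+1$ finite unions of disjoint balls,
so by \ref{FRAG} we may assume that $F\in B^{n+1}$. Choose a neighborhood $V$ of $Z$ such that the sets $F^i(V)$,
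$0\leq i<k$, are disjoint. After conjugating $a$ we may assume that all $O_i$ lie in $V$.

Put $a_i=c_i\cdots c_{k-1}$, and define
$$w=\prod_{i=0}^{k-1}F^ic_iF^{-i},\qquad y=\prod_{i=0}^{k-2}F^ia_{i+1}F^{-i}.$$
Factors with different indices commute, so $wy=\prod_{i=0}^{k-1}F^ia_iF^{-i}=a\,FyF^{-1}$. Thus $a=w\,[y,F]$. The
element $w$ is a product of commutators in disjoint balls, so it lies in $D\cap B$. The commutator $[y,F]$ lies in
$B^{2n+2}$.
\end{proof}

\begin{lemma}
\label{PAIRING}
Let $U$ be a dense open subset of $M$, where $M$ need not be smooth. Then $G(U)\,B^2\subseteq G(U)\,D$.
\end{lemma}

\begin{proof}
An element of $G(U)B^2$ can be written as $x_1ax_2$, where $a\in G(U)$ and $x_i$ is supported in the interior of a
closed coordinate disc $\Delta_i$. We claim that there is $\gamma\in G(M)$ with
$$\gamma(\Delta_1)\subseteq U\sm\Delta_2,\qquad \gamma^{-1}(\Delta_2)\subseteq U\sm\Delta_1.$$
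Let $p_i$ be the center of $\Delta_i$. Choose a small ball $O_i\subseteq U$ whose closure misses $\Delta_i$, and a
point $q_i\in O_i$. Let $\delta\in G(M)$ take $p_1$ to $q_2$ and $q_1$ to $p_2$. Let $\sigma_i\in G(M)$ fix $O_i$ and
contract $\Delta_i$ sufficiently close to $p_i$. Then $\gamma=\sigma_2^{-1}\delta\sigma_1$ has the required property.

The elements $x_1'=\gamma x_1\gamma^{-1}$ and $x_2'=\gamma^{-1}x_2\gamma$ lie in $G(U)$, and $x_1'$ commutes with
$x_2$. Put $y_1=x_1(x_2')^{-1}$, $y_2=(x_1')^{-1}x_2$ and $a'=x_2'ax_1'$. Then $\gamma y_1\gamma^{-1}=y_2^{-1}$, and so
$$x_1ax_2=y_1a'y_2=a'\cdot\big((a')^{-1}y_1a'\big)y_2\in G(U)\,D.\qedhere$$
\end{proof}

A closed topological four-manifold is handled by removing a point.

\begin{lemma}
\label{POINT}
In the setting {\rm(T)} we have $G(M)=G(M\sm x)\,B^2$ for every $x\in M$.
\end{lemma}

\begin{proof}
Let $f\in G(M)$. The path $f_t(x)$ can be deformed, relative to its ends, into the complement of a point. This
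complement is smoothable by \ref{QUINN}(1). So the path is homotopic to a concatenation of two smoothly embedded
arcs, which lie in balls $O_1\ni x$ and $O_2$. Choose $b_i\in G(O_i)$ which move a point along these arcs. Evaluation
at $x$ is a fibration from the group of compactly supported homeomorphisms to $M$. Hence $(b_2b_1)^{-1}f$ is
represented by an isotopy which fixes $x$ at all times. By (\ref{EXT}) it lies in $G(O_1)\,G(M\sm x)$. Therefore
$f\in G(O_2)\,G(O_1)\,G(M\sm x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}]
In the setting (S) put $M_1=M$. In the setting (T) put $M_1=M\sm x$, and give it a smooth structure by
\ref{QUINN}(1). Choose a pair of skeleta $K,L$ in $M_1$, and let $A=G(M_1\sm L)$ and $C=G(M_1\sm K)$. By Theorem
\ref{MAIN2} and Lemma \ref{POINT} every $f\in G(M)$ is conjugate to an element of $ACB^9$. Lemma \ref{THIN}, applied
in $M_1$, now gives $f\in B^{4n+15}$.

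Each $c\in C$ is conjugate to some $c'\in A$. Indeed, $M_1\sm K$ is thin, and the set $Z$ chosen for the support of $c$
can be moved off $L$ because $(n-m-1)+m<n$. Writing $c=c'\cdot(c')^{-1}c$ we obtain $AC\subseteq AD$. The open set
$M_1\sm L$ is dense in $M$, so five applications of Lemma \ref{PAIRING} give $AB^9\subseteq AB^{10}\subseteq AD^5$.
Finally $A\subseteq D^2$ by Lemma \ref{THIN}. Altogether
$$ACB^9\subseteq AD^6\subseteq D^8.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
1) Choose a ball $O$ with $g(O)\cap O=\emptyset$. If $x$ and $y$ are supported in $O$ then $[x,y]=[[x,g],y]$, which is
a product of four conjugates of $g^{\pm1}$. Every element of $B$ is conjugate into $G(O)$. By Lemma \ref{THIN}, applied
to the manifold $\RR^n$, every element of $G(O)$ is a product of two commutators of elements of $G(O)$. Theorem
\ref{MAIN} now gives the bound $8(4n+15)$. It follows that a conjugation invariant norm $\|\cdot\|$ is bounded by
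$8(4n+15)\|g\|$. A quasimorphism is bounded on commutators, and hence on products of eight of them.

2) Since the structure group is connected, bundles over a closed oriented surface are classified by its fundamental
group, which is the kernel of $G(M)\to\Diff^r_c(M)_0$. If the genus $k$ is at least eight, any element of this kernel can
be written as $\prod_{i=1}^k[x_i,y_i]$ in $G(M)$. The images of $x_i$ and $y_i$ in $\Diff^r_c(M)_0$ define a representation of
the surface group. By \cite{Mi} the associated flat bundle is classified by the given element, up to a universal sign.
\end{proof}

\end{document}
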